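\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\FT}{\mathfrak F}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\DR}{\mathrm{DR}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sw}{Sw}

\begin{document}

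\title[Optimal bounds for generic overconvergence]
{Optimal Bounds for the Generic Overconvergence of Relative Rigid Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary morphism of generic relative dimension $n$, we prove that
the relative rigid cohomology of an overconvergent $F$-isocrystal of rank $r$
with breaks at most $c$ is overconvergent, on all triples, outside a divisor
of degree $O(r(1+c)^{n+1})$. This order of growth is optimal for every
$n\geq 1$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be a perfect field of characteristic $p>0$ and let
$f:(X,\ol X)\to(Y,\ol Y)$ be a morphism of pairs over $k$ with
$\ol X\to\ol Y$ proper. For an overconvergent isocrystal $\cE$ on $(X,\ol X)$
and a triple $T=(Z,\ol Z,\cZ)$ over $(Y,\ol Y)$, we write
\[
H^i_T(X,\cE):=
R^if_{(X\times_YZ,\,\ol X\times_{\ol Y}\ol Z)/\cZ,\,\mathrm{rig}*}\cE
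\]
for the relative rigid cohomology. When $X\to Y$ is proper and smooth,
Berthelot's conjecture says that these sheaves form an overconvergent
isocrystal. It was proved by Ertl and Vezzani \cite{EV} for the constant
coefficient and by Qin \cite{Qin} in general. For an arbitrary $f$, one can
expect this only over a dense open subset of $Y$. In this paper we determine
how much of $Y$ has to be removed.

\begin{defn}\label{good}
We say that $\cE$ is \emph{good over} an open subset $U\subseteq Y$ if, for
every $i$, the sheaf $H^i_T(X,\cE)$ is a coherent
$j^\dagger\cO_{]\ol Z[}$-module for every triple $T$ over $(U,\ol Y)$, and
$u^*H^i_T(X,\cE)\to H^i_{T'}(X,\cE)$ is an isomorphism for every morphism
$u:T'\to T$ of such triples. In other words, $T\mapsto H^i_T(X,\cE)$ is an
overconvergent isocrystal on $(U,\ol Y)$.
\end{defn}

Shiho \cite[5.1, 5.3]{Sh3} constructed, for an $F$-isocrystal $\cE$, an
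overconvergent $F$-isocrystal on a dense open set $U$ which gives
$H^i_T(X,\cE)$ for a restricted class of triples. They must lie over a certain
proper covering of $\ol Y$, and must satisfy smoothness and normal crossing
conditions. The version for all triples is raised in
\cite[Remark 0.2(1)]{Sh3}.

In the statements of \cite{Sh3} the set $U$ is chosen before $\cE$, but in the
proof it comes from a semi-stable reduction of $\cE$. This dependence cannot be
avoided. For the projection $(x,y)\mapsto y$, the Dwork isocrystal
$\cL((y-a)x)$ has nonzero cohomology on the fibre $y=a$ and on no other fibre,
so $U$ must omit $a$. What one can ask for is a bound on $Y-U$ in terms of
numerical invariants of $\cE$. The construction by semi-stable reduction gives
no such bound.

We measure ramification on curves. A \emph{test curve} on $X$ is a
$k$-morphism $\gamma:C\to X$, where $C$ is a smooth connected curve over an
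algebraically closed extension of $k$. If $\ol X$ is proper and $\Gamma$ is a
finite set of test curves, let $c_\Gamma(\cE)\geq0$ be the largest break of the
$F$-isocrystals $\gamma^*\cE$ $(\gamma\in\Gamma)$ at their points at infinity.
Our main result is the following.

\begin{thm}\label{main}
Let $f:(X,\ol X)\to(Y,\ol Y)$ be a morphism of pairs with $\ol X\to\ol Y$
proper.
\begin{enumerate}
\item Every overconvergent $F$-isocrystal on $(X,\ol X)$ is good over a dense
open subset of $Y$, and its Frobenius structure induces one on each cohomology
isocrystal.
\item Assume that $\ol Y$ is an integral projective variety of positive
dimension with a fixed polarization, and that the generic fibre of $X\to Y$ has
dimension at most $n$. Then there are a constant $\kappa$ and a finite set
$\Gamma$ of test curves with the following property. Every overconvergent
$F$-isocrystal $\cE$ of rank at most $r$ on $(X,\ol X)$ is good over
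$Y-\Delta$ for an effective Cartier divisor $\Delta\subset\ol Y$ with
\[
\deg\Delta\leq\kappa\,r\,(1+c_\Gamma(\cE))^{n+1}.
\]
\end{enumerate}
\end{thm}

No smoothness is assumed for $f$ or for the triples. For a projection of affine
spaces the bound is explicit, and we show that it cannot be improved.

\begin{thm}\label{affine}
Let $f:\A^n\times\A^m\to\A^m$ be the projection, $m\geq1$. For an
overconvergent $F$-isocrystal $\cE$ of rank $r$ on $\A^{n+m}$, let $c$ be the
largest break at infinity of its restriction to the generic line.
\begin{enumerate}
\item $\cE$ is good outside a hypersurface of degree at most
$m^2r(c+3)^{n+1}$.
\item Let $m=1$ and $n\geq1$. Assume that $k$ is algebraically closed and that
the coefficient field contains a $(p-1)$-th root of $-p$. For every $r\geq1$ and
every power $q>1$ of $p$, there is an $\cE$ of rank $r$ as follows.
\begin{itemize}
\item If $n$ is odd, then $c\leq q+1$, and every open set over which $\cE$ is
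good omits at least $rq^{n+1}$ points.
\item If $n$ is even, then $c\leq3q$, and every such open set omits at least
$r(q-1)q^n$ points.
\end{itemize}
\end{enumerate}
\end{thm}

So for $m=1$, $n$ odd and breaks at most $c=q+1$, the largest possible number
of exceptional points lies between $r(c-1)^{n+1}$ and $r(c+3)^{n+1}$. Here
even the leading constant is optimal.

Let us mention the closest earlier results. Kedlaya \cite{Ke4} proved generic
coherence for the affine line over a smooth affine base. Direct images in the
sense of arithmetic $\cD$-modules are generically isocrystals by the work of
Caro and Tsuzuki \cite{Ca1,Ca2,CaT}, and Lazda \cite{La} compares this theory
with constructible isocrystals. These results are qualitative. For $\ell$-adic
sheaves, Sawin, Forey, Fres\'an and Kowalski \cite[\S6]{SFFK} bound the
exceptional set in the generic base change theorem by a function of the
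complexity, and Hu and Teyssier \cite{HT} bound Betti numbers in terms of rank
and ramification.

As a tool we prove a $p$-adic form of the estimate of \cite{HT} on affine
space. From \cite{HT} we also take the ideas of twisting by a more ramified
Artin--Schreier object and of reducing to affine space by finite \'etale maps.
The degeneration argument is of the kind used in \cite{Ke5} and \cite{WZ}, and
the principle that Betti numbers of linear sections control singular loci comes
from \cite{SFFK}.

The paper is organized as follows. In Section 1, we collect descent properties
and show that, for a relative affine space, finiteness of a single de Rham
complex implies goodness on all triples. In Section 2, we compute the cohomology
of a sufficiently ramified twist. In Section 3, we deduce estimates for
arithmetic $\cD$-modules. In Section 4, we prove Theorem \ref{affine}. The
singularities of the direct image in codimension $j$ have degree
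$O(r(1+c)^{n+j})$, and interpolation places them all in a hypersurface of degree
$O(r(1+c)^{n+1})$. In Section 5, we reduce Theorem \ref{main} to this case, by a
d\'evissage which is independent of $\cE$ and does not raise the relative
dimension.

\section*{Convention}

(1) $V$ is a complete discrete valuation ring of mixed characteristic with
perfect residue field $k$ and fraction field $K$, and $\sigma$ is a lift to $V$
of a power of Frobenius. Frobenius structures may be taken with respect to any
power of $\sigma$. A variety is a separated $k$-scheme of finite type. Over a
perfect extension $k'$ of $k$ we use $K'=K\otimes_{W(k)}W(k')$.

(2) Pairs and triples are as in \cite{ChT,Sh3}. When $(Y,\ol Y)$ is fixed, an
isocrystal on a $Y$-variety $X$ means an overconvergent isocrystal on
$(X,\ol X)/K$, for a compactification $\ol X$ proper over $\ol Y$. This notion
and $H^i_T(X,\cE)$ are independent of $\ol X$. If no $\ol Y$ is specified,
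compactifications are proper over $k$.

(3) Let $\pi^{p-1}=-p$. For a polynomial $g$ with a lift $\tilde g$, we denote
by $\cL(g)$ the rank one $F$-isocrystal with connection $d+\pi\,d\tilde g$. We
have $\cL(g^p)\cong\cL(g)$, and the breaks of $\cL(g)$ on a curve are at most
the pole orders of $g$. Finite extensions of $K$ do not change the dimensions
and degrees which we estimate. In such estimates we therefore adjoin $\pi$, and
enlarge $k$ finitely whenever we need a general rational point.

(4) The breaks of an $F$-isocrystal at a point at infinity of a curve are the
upper numbering breaks of its local monodromy representation. They agree with
the slopes of Christol and Mebkhout (see \cite{Ke3}). In particular, if the
largest break at $\infty\in\PP^1$ is $c$, then the generic radius of convergence
at $|t|=\rho$ is $\rho^{1-c}$ for $\rho>1$ close to $1$. Radii are taken in
$p^{\Q}$.

\section{Descent and base change}

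In this section, we prove the results which allow us to treat all triples at
once. Fix a pair $(Y,\ol Y)$.

Consider the abelian category of systems $T\mapsto\cF_T$ of
$j^\dagger\cO$-modules on the triples over $(U,\ol Y)$, with compatible maps
$u^*\cF_T\to\cF_{T'}$. The realizations of an overconvergent isocrystal are
locally free, since locally they come from coherent modules with connection on
smooth spaces. It follows that \emph{overconvergent isocrystals are stable under
kernels, cokernels and extensions in this category}. Indeed, cokernels commute
with pull-back, kernels do so because the cokernel and the image are flat, and
for extensions we use the five lemma. So goodness passes to direct summands, and
through the sequences in the next proposition.

\begin{prop}\label{descent}
Let $\cE$ be an isocrystal on a $Y$-variety $X$. For $X'\to X$, write
$H^i_T(X')$ for the cohomology of its pull-back. The following hold functorially
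in $T$.
\begin{enumerate}
\item A finite open covering $X=\bigcup X_a$ gives a spectral sequence
\[
E_1^{s,t}=\bigoplus_{a_0<\dots<a_s}H^t_T(X_{a_0}\cap\dots\cap X_{a_s})
\Longrightarrow H_T^{s+t}(X).
\]
\item Let $X'\to X$ be proper and surjective, and let a finite group $G$ act on
$X'$ over $X$. Let $D\subseteq X$ be closed, with inverse image $D'$, and assume
that $G$ is transitive on the geometric fibres over $X-D$. Then there is a long
exact sequence
\[
\cdots\to H^i_T(X)\to H^i_T(X')^G\oplus H^i_T(D)\to H^i_T(D')^G\to\cdots.
\]
In particular, $H^i_T$ is invariant under finite universal homeomorphisms.
\item If $g:X\to W$ is a finite \'etale morphism over $Y$, then
$H^i_T(W,g_*\cE)\cong H^i_T(X,\cE)$.
\end{enumerate}
\end{prop}

\begin{proof}
As in \cite{Bes}, we can represent the cohomology by complexes which are
functorial in $X'$ and $T$. If $X'$ is affine, a finite set $S$ of generators of
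$\cO(X')$ embeds $X'\times_YZ$ in $(\wh\PP^1)^S\times\cZ$. Push forward the
Godement resolution of the relative overconvergent de Rham complex for this
embedding, and take the colimit over $S$. The transition maps are
quasi-isomorphisms. For a general $X'$, take the homotopy limit over the affine
varieties mapping to it.

This functor takes values in degrees $\geq0$. It satisfies descent for open
coverings \cite{ChT}, which gives (1), and for proper surjections \cite{T}.
Hence it satisfies cohomological descent for the $h$-topology. So (2) follows
from the exactness of the sequence of $h$-sheaves
\[
0\to\Q_h(D')_G\to\Q_h(X')_G\oplus\Q_h(D)\to\Q_h(X)\to0
\]
(compare \cite[\S3.3]{CD}). Exactness can be checked on valuation rings $O$ with
algebraically closed fraction field \cite{GK}. There it holds because
$(X'(O)-D'(O))/G\to X(O)-D(O)$ is bijective, by the valuative criterion.
Finally, the map in (3) is induced by $g^*g_*\cE\to\cE$. By descent along a
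finite \'etale covering of $W$ we may assume that $g$ is split, and then it is
clearly an isomorphism.
\end{proof}

Now let $\ol Y$ be $\PP^m$ or $\A^m$, with its standard formal lift $\cP$. Let
$U=\{h\neq0\}\subseteq\A^m$ for a nonzero $h\in k[y_1,\dots,y_m]$, with lift
$\tilde h$. For $\rho>1$, let $A_\rho$ be the algebra of the affinoid
\[
\{|\tilde h|\geq\rho^{-1},\ |y_i|\leq\rho\}\quad(\ol Y=\PP^m),\qquad
\{|\tilde h|\geq\rho^{-1},\ |y_i|\leq1\}\quad(\ol Y=\A^m).
\]
These affinoids are cofinal among the strict neighborhoods of $]U[$. For $\rho$
close to $1$, an isocrystal $\cE$ on $\A^n\times U$ gives a finite projective
$A_\rho\langle x_1/\rho,\dots,x_n/\rho\rangle$-module with connection. Let
$\DR_\rho$ be its de Rham complex relative to $A_\rho$, and put
$A=\varinjlim A_\rho$, $\DR=\varinjlim\DR_\rho$.

\begin{prop}\label{bridge}
Assume that each $H^i(\DR)$ is a finite projective $A$-module.
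\begin{enumerate}
\item Let $R=\varinjlim R_\lambda$ be a filtered colimit of Banach $K$-algebras,
and let $A\to R$ be induced by a morphism of inductive systems. Then
\[
R\otimes_AH^i(\DR)\xrightarrow{\ \sim\ }
H^i\Bigl(\varinjlim_{\rho,\lambda}R_\lambda\wh\otimes_{A_\rho}\DR_\rho\Bigr).
\]
\item $\cE$ is good over $U$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Choose an $A$-linear map $\bigoplus H^i(\DR)[-i]\to\DR$ which induces the
identity on cohomology. It is defined over $A_\rho$ for $\rho$ close to $1$. Let
$Q_\rho$ be its cone there. This is a bounded complex whose terms are direct
summands of $c_0(\mathbb N,A_\rho)$, and $\varinjlim Q_\rho$ is exact. We prove
the following claim, which implies (1) because its conclusion survives completed
tensor products.

\smallskip\noindent
\textbf{Claim.} For each $\rho$ there is $\rho'$ such that the transition map
$\iota:Q_\rho\to Q_{\rho'}$ is null-homotopic by a continuous $A_\rho$-linear
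homotopy.
\smallskip

Fix $i$ and $\rho'$, and let $B$ be the Banach space of cocycles in
$Q^i_{\rho'}$. Take a sequence $\rho_\nu\leq\rho'$ decreasing to $1$. The images
of the Banach spaces
\[
\{(z,w)\in B\times Q^{i-1}_{\rho_\nu}\mid z=dw\text{ in }Q^i_{\rho_\nu}\}
\]
cover $B$. By Baire's theorem and the open mapping theorem, one of these spaces
maps onto $B$ by an open map. So every bounded family in $B$ has a bounded family
of primitives in $Q^{i-1}_{\rho_\nu}$. Hence every continuous $A_\rho$-linear map
from $c_0(\mathbb N,A_\rho)$, or from a direct summand of it, to $B$ lifts to
$Q^{i-1}_{\rho_\nu}$.

We now construct the homotopy $s$ by descending induction on the degree. If
$\iota=ds+sd$ in degrees $>i$, then $\iota-sd$ maps $Q^i_\rho$ to cocycles, and
so it lifts after we decrease $\rho'$. This proves the claim.

(2) Both conditions of Definition \ref{good} are local on $\cZ$. They are also
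local on $Z$. Indeed, coherent $j^\dagger\cO$-modules glue along open coverings
of $Z$ \cite[\S2.1]{Be1}. Moreover $H^i_T$ is computed on $\wh\PP^n\times\cZ$,
which is quasi-compact over $\cZ$, so it commutes with $j^\dagger_{Z'}$ for
$Z'\subseteq Z$ open. So let $\cZ=\operatorname{Spf}R_0$ and
$Z=\ol Z\cap\{g\neq0\}$ with $g\in R_0$.

We may also assume that there is a morphism of triples $T\to(U,\ol Y,\cP)$. If
$\ol Y=\A^m$, it suffices to lift the coordinates to $R_0$. If $\ol Y=\PP^m$,
lift the coordinates of $Z\to\A^m$ to $R_0[1/g]$. Replace $\cZ$ by the completion
of the closure of their graph in $\PP^m_{R_0}$, and $\ol Z$ by the closure of $Z$
in it. This modification is proper and is an isomorphism around $Z$. By the
strong fibration theorem \cite[1.3.5]{Be1}, it changes neither the small strict
neighborhoods nor the cohomology. The same holds for its pull-back to any triple
over $T$.

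Let $W\subseteq\,]\ol Z[$ be an affinoid open and put
$R_\lambda=\cO(W\cap\{|g|\geq\lambda\})$ for $\lambda<1$. The cohomology of the
relative overconvergent de Rham complex on $W\times\PP^n$ is the right hand side
of (1). Sheafifying in $W$, we obtain
\[
j^\dagger\cO_{]\ol Z[}\otimes_AH^i(\DR)\xrightarrow{\ \sim\ }
H^i_T(\A^n\times U,\cE).
\]
This map is the pull-back of cocycles, so it is compatible with morphisms
$T'\to T$. Both conditions follow.
\end{proof}

\section{Cohomology of ramified twists}

In this section, we show that the cohomology of an isocrystal on $\A^N$ can be
computed exactly after a twist which dominates its ramification.

Let $\cE$ be an overconvergent $F$-isocrystal of rank $r$ on $\A^N$. Finite
projective modules over $K\langle x_1,\dots,x_N\rangle^\dagger$ are free
\cite[\S6]{Ke1}. So we can choose a basis, and regard $\cE$ as a connection
$(\nabla_1,\dots,\nabla_N)$ on $M_\rho=K\langle x/\rho\rangle^r$ for $\rho>1$
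close to $1$. We give $M_\rho$ the Gauss norm $|\cdot|_\rho$, and denote the
matrix of $\nabla^\alpha/\alpha!$ on the basis by $G_\alpha$.

\begin{defn}
Let $c\geq0$. We say that $\cE$ has \emph{growth at most $c$} if, for all
$\rho>1$ close to $1$ and all $b>c$, we have
$|G_\alpha|_\rho=O(\rho^{b|\alpha|})$.
\end{defn}

By the Leibniz rule, this is equivalent to the same bound for the operator norm
of $\nabla^\alpha/\alpha!$ on $M_\rho$. Looking at the Taylor series
$\sum G_\alpha(x)h^\alpha$, we see that the condition is stable under extension
of $K$, under pull-back by affine linear maps, and under tensor product with
$\cL(\xi)$ for a linear form $\xi$.

By the \emph{generic line} we mean the test curve $x=a+vt$ over the algebraic
closure of $k(a_1,\dots,a_N,v_1,\dots,v_N)$.

\begin{lem}\label{growth}
If the breaks at infinity of $\cE$ on the generic line are at most $c$, then
$\cE$ has growth at most $c$.
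\end{lem}

\begin{proof}
Lifts of $a$ and $v$ to $K'$ induce the Gauss norm on $K[a,v]$. On the generic
line, the matrix of $\nabla_t^j/j!$ is
$H_j=\sum_{|\alpha|=j}G_\alpha(a+vt)v^\alpha$. By Convention (4), we have
$|H_j|_\rho=O(\rho^{(b-1)j})$ for $\rho$ close to $1$ and $b>c$. The
substitutions $x=a+vt$ and $v=(x-a)/t$ give an isometry
\[
K\langle a,v,t/\rho,\rho/t\rangle\cong K\langle a,x/\rho,t/\rho,\rho/t\rangle.
\]
It sends $t^jH_j$ to $\sum_{|\alpha|=j}G_\alpha(x)(x-a)^\alpha$, in which the
coefficient of $a^\alpha$ is $\pm G_\alpha(x)$ for $|\alpha|=j$. Hence
$|G_\alpha|_\rho\leq\rho^j|H_j|_\rho=O(\rho^{bj})$.
\end{proof}

\begin{prop}\label{twist}
Assume that $\cE$ has growth at most $c$. Let $d>c+1$ be an integer prime to $p$,
put $P=x_1^d+\dots+x_N^d$, and let $t\in k^\times$. Then
$H^i_{\mathrm{rig}}(\A^N,\cE\otimes\cL(tP))$ is zero for $i\neq N$ and has
dimension $r(d-1)^N$ for $i=N$.
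\end{prop}

\begin{proof}
Put $e=d-1$ and lift $t$ to $V$. The cohomology is the colimit over $\rho$ of
that of the Koszul complex of the commuting operators
$D_i=\nabla_i+\pi td\,x_i^e$ on $M_\rho$. Fix $\rho$ close to $1$.

First we show that a power of $D_i$ is close to a multiplication operator. Recall
that $|\pi^j/j!|=|\pi|^{s(j)}\leq1$, where $s(j)$ is the sum of the $p$-adic
digits of $j$. We have
\begin{align*}
\sum_j\frac{D_i^j}{j!}h^j
&=\exp\bigl(\pi t((x_i+h)^d-x_i^d)\bigr)\sum_j\frac{\nabla_i^j}{j!}h^j
=\exp(\pi td\,x_i^eh)\sum_jS_jh^j,\\
\text{where}\quad\sum_jS_jh^j
&:=\prod_{l=2}^d\exp\Bigl(\pi t\tbinom dl x_i^{d-l}h^l\Bigr)
\sum_j\frac{\nabla_i^j}{j!}h^j.
\end{align*}
The coefficient of $h^j$ in the product over $l$ has norm at most $\rho^{ej/2}$.
So $S_0=1$ and $\|S_j\|\leq\beta\rho^{bj}$ for some constant $\beta$ and some
$b<e$. For a power $q$ of $p$, we get
\[
\frac{D_i^q}{q!}=\sum_{j=0}^q\frac{(\pi td)^{q-j}}{(q-j)!}\,x_i^{e(q-j)}S_j.
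\]
The term $j=0$ has norm $|\pi|\rho^{eq}$. The ratio of the norm of the $j$-th
term to this is at most
\[
\beta\,|\pi|^{s(q-j)-1}\rho^{-(e-b)j}.
\]
This is less than $1$ for all $j\geq j_0$, where $j_0$ is independent of $q$. For
$0<j<j_0$ it is less than $1$ when $q$ is large, because $s(q-j)\to\infty$ as
$q\to\infty$. Hence, for large $q$ and all $i$, a nonzero scalar multiple of
$D_i^q$ differs from multiplication by $x_i^{eq}$ by an operator of norm less
than $\rho^{eq}$.

The norm filtration on $M_\rho$ is complete and discretely indexed. Its graded
module is $(\operatorname{gr}K)[x]^r$, on which $x_1^{eq},\dots,x_N^{eq}$ is a
regular sequence. So the Koszul complex of $D_1^q,\dots,D_N^q$ on $M_\rho$ has
cohomology only in degree $N$, of dimension $r(eq)^N$.

Put $R=K[D]/(D_1^q,\dots,D_N^q)$, where $K[D]=K[D_1,\dots,D_N]$ is the polynomial
ring. We have shown that $M_\rho\otimes^L_{K[D]}R$ is a finite $R$-module placed
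in degree $0$. It has finite flat dimension, because $K[D]$ is regular. Since $R$
is an Artinian local ring, this module is free, of rank $r(eq)^N/q^N=re^N$.
Tensoring with $K$ over $R$, we see that the Koszul complex of $D_1,\dots,D_N$ on
$M_\rho$ has cohomology only in degree $N$, of dimension $re^N$.

Finally, let $1<\rho'<\rho$. The subspace $\sum D_iM_{\rho'}$ is the image of a
Banach space and has finite codimension, so it is closed. Since $M_\rho$ is dense
in $M_{\rho'}$, the transition map on cohomology is surjective, and hence
bijective.
\end{proof}

\section{Estimates for arithmetic $\cD$-modules}

In this section, we bound Betti numbers and explain how they count
singularities. We use the following facts on the categories
$D^b_{\mathrm{hol}}(X/K)$ of quasi-projective varieties. See \cite[\S1.1]{Ab} and
\cite[\S1]{AC}, which build on \cite{Ca1,Ca2,CaT}.

\smallskip
(A) There are operations $f^+,f_+,f_!,f^!,\otimes,\mathbb D$. They satisfy base
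change, the projection formula, localization and Poincar\'e duality.

(B) There is a bounded $t$-structure, analogous to the perverse one, with
cohomology functors $\cH^i$. We call the objects of its heart \emph{modules}. They
have finite length, and the simple ones are intermediate extensions. The functor
$\mathbb D$ is exact, and so is $f^+[n]$ for $f$ smooth of relative dimension
$n$. If $f$ is affine, then $f_!$ is left exact, and it is exact if $f$ is
moreover an immersion. In particular, for the inclusion $i$ of a Cartier divisor
and a module $\cS$, the complex $i^+\cS$ lies in degrees $-1$ and $0$, and
$i_+\cH^0i^+\cS$ is a quotient of $\cS$.

(C) If $X$ is smooth of dimension $N$, an overconvergent $F$-isocrystal $\cE$
defines an object, denoted by the same letter, such that $\cE[N]$ is a module.
This is compatible with pull-back, tensor product and duals. A complex is called
\emph{smooth} if its cohomology modules come from overconvergent isocrystals.
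Smooth modules are stable under subquotients, extensions and duality. Every
complex is smooth on a dense open subset, so a module has a generic rank $\rk$.

(D) Let $j:U\to\A^1$ be a dense open subset whose complement consists of
rational points, let $\cF[1]$ be a smooth module on $U$, and put
$\cS=j_{!+}(\cF[1])$. For $z\notin U$, let $h_z\leq\rk\cF$ be the dimension of
the space of horizontal sections of $\cF$ over the Robba ring at $z$. Then
$i_z^+\cS$ lies in degree $-1$ and has dimension $h_z$, and $\cS$ is smooth at
$z$ if $h_z=\rk\cF$ (see \cite[\S1.5]{AC} and \cite{AM}). The
Grothendieck--Ogg--Shafarevich formula \cite[\S4]{Ke5} therefore reads
\[
\chi_c(\A^1,\cS)=\Sw_\infty\cF-\rk\cF+\sum_{z\in\A^1-U}(\rk\cF-h_z+\Sw_z\cF).
\]

(E) In the situation of Proposition \ref{bridge}, for either choice of $\ol Y$,
let $\cE$ be an $F$-isocrystal and let $f$ be the projection. Then
$\mathrm{sp}_*\cE$ is overholonomic on $\wh\PP^n\times\cP$ \cite{CaT}. Its direct
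image $f_+\cE$ is computed by the relative de Rham complex \cite[\S4.3]{Be2}. It
is overholonomic, and so it is smooth over a dense open subset of $U$
\cite{Ca1,Ca2}.

\begin{lem}\label{compare}
In the situation of {\rm(E)}, assume that $f_+\cE$ is smooth on $U$. Then the
$H^i(\DR)$, with the Gauss--Manin connection, are the modules of sections of the
isocrystals defined by $f_+\cE$. In particular, $\cE$ is good over $U$.
\end{lem}

\begin{proof}
Both $]U[$ and $]\A^n\times U[$ have cofinal systems of affinoid strict
neighborhoods. So coherent $j^\dagger\cO$-modules have no higher cohomology there.
Applied to $\A^n\times U$, this shows that $R\Gamma(\cP,f_+\cE)$ is $\DR$ up to
shift. Applied to $U$, it shows that the hypercohomology spectral sequence of
$f_+\cE$ degenerates. This gives the first assertion, and the second follows from
Proposition \ref{bridge}.
\end{proof}

For $m=0$, the lemma identifies the rigid cohomology of $\A^n$ with its
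$\cD$-module cohomology.

The Fourier transform on $\A^m$ is
\[
\FT\cK=\mathrm{pr}_{2!}\bigl(\mathrm{pr}_1^+\cK\otimes\cL(\langle y,\xi\rangle)\bigr)[m].
\]
It is an exact equivalence (cf.\ \cite{NH}). Indeed, by the inversion formula its
inverse is the transform with the opposite kernel, and both are left exact by (B).
The fibre of $\FT\cK$ at $\xi$ is $R\Gamma_c(\A^m,\cK\otimes\cL(\xi))[m]$.

For a module $\cS$, put $\mu(\cS)=\rk\FT\cS$. This is additive in exact sequences,
and it is equal to $1$ for the simple module supported at a rational point. For a
complex, put $\mu(\cK)=\sum_i\mu(\cH^i\cK)$. By exactness, we have
\begin{equation}\label{mu}
\dim H^i_c(\A^m,\cK\otimes\cL(\xi))=\mu(\cH^i\cK)
\qquad\text{for general }\xi.
\end{equation}

\begin{lem}\label{line}
Let $\cS$ be a module on $\A^1$.
\begin{enumerate}
\item $\dim H^{-1}(i_z^+\cS)\leq\rk\cS$ for every rational point $z$.
\item $\dim H^1_c(\A^1,\cS)\leq\rk\cS$.
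\item $\cS$ is smooth outside a set of at most $\mu(\cS)$ geometric points.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\cS$ is smooth outside a set of rational points. All three
assertions pass to extensions, so let $\cS$ be simple. They are clear if it has
finite support. Otherwise $\cS=j_{!+}(\cF[1])$, and (1) follows from (D). For (2),
note that $H^1_c(\A^1,\cS)$ is dual to $\operatorname{Hom}(\cS,K[1])$, and that
$K[1]$ is simple of rank one.

For (3), let $W$ be an irreducible constituent of the local monodromy of $\cF$ at
$\infty$. If $W\otimes\cL(\xi)$ has break less than $1$, then $W\otimes\cL(\xi')$
has break $1$ for every $\xi'\neq\xi$. So
$\Sw_\infty(\cF\otimes\cL(\xi))\geq\rk\cF$ for general $\xi$. The twist does not
change $h_z$ for $z\in\A^1$. By \eqref{mu} and (D), we obtain
$\mu(\cS)\geq\sum_z(\rk\cF-h_z)$. Each point where $\cS$ is not smooth contributes
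at least $1$ to this sum.
\end{proof}

The next proposition is the $p$-adic form of the estimate of \cite{HT}.

\begin{prop}\label{betti}
Let $\cE$ be an overconvergent $F$-isocrystal of rank $r$ on $\A^N$ with growth at
most $c$, and let $d>c+1$ be prime to $p$. Then $\dim H^i(\A^N,\cE)\leq r(d-1)^i$
for all $i$. In particular,
\[
\sum_i\dim H^i_c(\A^N,\cE^\vee)=\sum_{i=0}^N\dim H^i(\A^N,\cE)\leq rd^N.
\]
\end{prop}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. First let $i=N$. With $P$
as in Proposition \ref{twist}, consider the complex
\[
\cK=\mathrm{pr}_{2!}\bigl(\mathrm{pr}_1^+\cE^\vee\otimes\cL(-tP)\bigr)[N+1]
\]
on the $t$-line. It lies in degrees $\geq0$ by (B). So
$H^{-1}(i_t^+\cH^0\cK)=H^{-1}(i_t^+\cK)$, and this space is dual to
$H^N(\A^N,\cE\otimes\cL(tP))$. Proposition \ref{twist} gives
$\rk\cH^0\cK=r(d-1)^N$. Lemma \ref{line}(1) at $t=0$ then gives the bound.

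Next we treat the degrees $N-i$ with $i\geq1$. By \eqref{mu}, there is a nonzero
linear form $\xi$ such that $R\Gamma_c(\A^N,\cE^\vee\otimes\cL(t\xi))$ lies in
degree $N$ for almost all $t$. Now put $\cK=\xi_!\cE^\vee[N]$, a complex on $\A^1$.
By the projection formula and \eqref{mu}, the module $\FT\cH^i\cK$ has finite
support for $i\neq0$. Taking the fibre at $0$, we see that
$R\Gamma_c(\A^1,\cH^i\cK)$ lies in degree $1$ for $i\neq0$, and in degrees $0$ and
$1$ for $i=0$. Hence
\[
H_c^{N+i}(\A^N,\cE^\vee)=H^1_c(\A^1,\cH^{i-1}\cK)\qquad(i\geq1).
\]
By Lemma \ref{line}(2), its dimension is at most
$\rk\cH^{i-1}\cK=\dim H_c^{N+i-2}(\Lambda,\cE^\vee)$, where $\Lambda$ is a general
fibre of $\xi$. By duality, this says that
$\dim H^{N-i}(\A^N,\cE)\leq\dim H^{N-i}(\Lambda,\cE)$. The induction hypothesis
applies to $\cE|_\Lambda$, which has growth at most $c$.
\end{proof}

\section{Overconvergence in the case of affine spaces}

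In this section, we prove Theorem \ref{affine}. We need two more known results.

The first is Kedlaya's extension criterion \cite[3.4.3, \S4.4, 5.2.1, 5.3.1]{Ke6}.
Let $U$ be a dense open subset of a smooth variety $U'$. Restriction of
overconvergent isocrystals from $U'$ to $U$ is fully faithful. Its essential image
is stable under subquotients, and consists of the isocrystals with constant
monodromy along a dense open subset of each divisorial component of $U'-U$. Write
the tube of a small affine open subset of such a component as the product of an
affinoid $W$ and an open disc. Then constancy can be tested on a single fibre,
obtained from any isometric embedding of $\cO(W)$ into a complete field.

The second is Chardin's bound \cite{Cha}. For a geometrically reduced projective
scheme of pure dimension $s$ and degree $\delta$, the Hilbert function in degree
$D\geq1$ is at most $\delta\binom{D+s}{s}$.

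\begin{lem}\label{interpolation}
A closed subset of $\A^m$ of pure codimension $j\geq1$ and degree at most $\delta$
lies in a hypersurface of degree at most $m\delta^{1/j}$.
\end{lem}

\begin{proof}
We may assume that the subset is nonempty. For $D=\lfloor m\delta^{1/j}\rfloor$, we
have
\[
\binom{D+m}{m}\Big/\binom{D+m-j}{m-j}=\prod_{i=m-j+1}^m\frac{D+i}{i}
\geq\Bigl(\frac{D+m}{m}\Bigr)^j>\delta.
\]
By Chardin's bound, a nonzero polynomial of degree at most $D$ vanishes on the
subset.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}(1)]
By Lemma \ref{growth}, $\cE$ has growth at most $c$, and this is all that we use.
Choose $d$ prime to $p$ with $c+1<d\leq c+3$. Put $\cK=f_!\cE^\vee$, which is dual
to $f_+\cE$ up to shift. By Lemma \ref{compare}, it suffices to show that $\cK$ is
smooth outside a hypersurface of degree at most $m^2rd^{n+1}$.

Let $i_\Lambda:\Lambda\to\A^m$ be an affine subspace of dimension $j$. For every
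linear form $\xi$ on $\Lambda$, the isocrystal
$\cE|_{\A^n\times\Lambda}\otimes\cL(-\xi)$ has growth at most $c$. So base change,
\eqref{mu} and Proposition \ref{betti} give
\begin{equation}\label{slice}
\mu(i_\Lambda^+\cK)\leq rd^{n+j}.
\end{equation}
If $m=1$, then Lemma \ref{line}(3) shows that $\cK$ is smooth outside at most
$rd^{n+1}$ geometric points. This proves the theorem in this case, so let $m\geq2$.

\smallskip
\emph{Step 1: the singular locus.} Choose a squarefree polynomial $h$ such that
$\cK$ is smooth on $U=\{h\neq0\}$. Let $\cF$ be the direct sum of the
$F$-isocrystals on $U$ defined by $f_+\cE$. Let $\Sigma_0$ be the union of the
components of $\{h=0\}$ along which $\cF$ has nonconstant monodromy. For
$1\leq j\leq m$, let $\Sigma_j$ be the union of the supports of codimension $j$ of
the simple constituents of the modules $\cH^i\cK$.

By Kedlaya's criterion, every subquotient of $\cF^\vee$ extends to $\A^m-\Sigma_0$.
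By (C), this extension is its intermediate extension. So every constituent with
full support is smooth on $\A^m-\Sigma_0$. Since smooth modules are stable under
extensions, $\cK$ is smooth outside $\Sigma_0\cup\Sigma_1\cup\dots\cup\Sigma_m$.
These sets are defined over $k$, and we may enlarge $k$ to estimate their degrees.

\smallskip
\emph{Step 2: $\deg\Sigma_j\leq rd^{n+j}$ for $j\geq1$.} If a hyperplane
$i:H\to\A^m$ contains the support of no constituent of a module $\cS$, then
$i^+\cS[-1]$ is a module by (B). Cutting by $m-j$ general hyperplanes in turn, we
find a subspace $\Lambda$ of dimension $j$ with two properties:
\begin{itemize}
\item $i_\Lambda^+\cS[j-m]$ is a module for every constituent $\cS$ of every
$\cH^i\cK$;
\item $\Lambda\cap\Sigma_j$ consists of $\deg\Sigma_j$ distinct rational points,
and at each of them some constituent with support of codimension $j$ has a nonzero
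fibre.
\end{itemize}
By the first property, the cohomology modules of $i_\Lambda^+\cK$ are filtered by
the modules $i_\Lambda^+\cS[j-m]$. By the second, they have a constituent supported
at each point of $\Lambda\cap\Sigma_j$. Hence $\deg\Sigma_j\leq\mu(i_\Lambda^+\cK)$,
and we apply \eqref{slice}.

\smallskip
\emph{Step 3: $\deg\Sigma_0\leq rd^{n+1}$.} A general line meets $\{h=0\}$
transversally in $\deg h$ points. So, after a linear change of coordinates, $h$ is
monic of degree $\deg h$ in $y_1$ and separable over $k(y_2,\dots,y_m)$. Let $k'$ be
the algebraic closure of this field, and let $\Lambda=\A^1_{k'}$ be the geometric
generic fibre of $(y_2,\dots,y_m):\A^m\to\A^{m-1}$. It meets $\Sigma_0$ in
$\deg\Sigma_0$ distinct points.

Near the generic point of a component of $\Sigma_0$, the functions
$\tilde h,y_2,\dots,y_m$ are \'etale coordinates. So the tube there is, over
$\A^{m-1}$, the product of an affinoid $W\subset\{\tilde h=0\}$ and the open unit
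disc with coordinate $\tilde h$. By Hensel's lemma, a point $z$ of $\Lambda$ on this
component gives an isometric embedding $\cO(W)\to K'$. The corresponding fibre of
the tube is the residue disc of $z$ in $\Lambda$. By Kedlaya's criterion,
$\cF|_{\Lambda\cap U}$ has nonconstant monodromy at $z$.

Let $\cE'$ be the restriction of $\cE$ to $\A^n\times\Lambda$. It has growth at most
$c$. By Lemma \ref{compare} and Proposition \ref{bridge}(1), the direct sum of the
isocrystals defined by $f_+\cE'$ is $\cF|_{\Lambda\cap U}$ on a dense open subset of
$\Lambda$. So $f_+\cE'$ is smooth at no point of $\Lambda\cap\Sigma_0$. The case
$m=1$ over $k'$ gives $\deg\Sigma_0\leq rd^{n+1}$.

\smallskip
\emph{Step 4: interpolation.} The sets $\Sigma_0$ and $\Sigma_1$ are hypersurfaces
of degree at most $rd^{n+1}$. For $j\geq2$, Lemma \ref{interpolation} places
$\Sigma_j$ in a hypersurface over $k$ of degree at most
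\[
m(rd^{n+j})^{1/j}\leq m\,rd^{n+1}.
\]
The union of all these hypersurfaces has degree at most
$(2+m(m-1))rd^{n+1}\leq m^2rd^{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}(2)]
Write $n=2s-1$ or $n=2s$. Take coordinates $w_1,\dots,w_s$, $u_1,\dots,u_{s-1}$ on
$\A^n$, with one more coordinate $v$ if $n$ is even. Let $y$ be the coordinate on
the base, and put
\[
u_0=y,\qquad
u_s=\begin{cases}y&(n\text{ odd}),\\ y+P(v)&(n\text{ even}),\end{cases}
\qquad P(v)=v^p+v(v^{q-1}-1)^2.
\]
Consider the polynomial
\[
g=\sum_{i=1}^s(w_iu_{i-1}^q-w_i^qu_i).
\]
It has degree $q+1$ if $n$ is odd, and $3q-1$ if $n$ is even. By Convention (3),
\[
\cL(g)\cong\cL\Bigl(\sum_iw_i^q(u_{i-1}^{q^2}-u_i)\Bigr).
\]
The universal homeomorphism $w_i\mapsto w_i^q$ does not change cohomology, and the
Fourier transform of the constant module is the simple module supported at the
origin. So, for $y\in k$, the total dimension of the cohomology of $\cL(g)$ on the
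fibre over $y$ is the number of points of the finite set
\[
B_y=\{u_i=u_{i-1}^{q^2}\ \ (1\leq i\leq s)\}\subseteq\A^{n-s}.
\]
By considering the triples $(\operatorname{Spec}k,\operatorname{Spec}k,
\operatorname{Spf}V)$, we see that $\#B_y$ is constant on any open set over which
$\cL(g)$ is good.

If $n$ is odd, then $B_y$ is nonempty exactly when $y^{q^{n+1}}=y$. This gives
$q^{n+1}$ exceptional points. If $n$ is even, then
$B_y=\{v\mid P(v)=y^{q^n}-y\}$. We have $P'=1-v^{2q-2}\neq0$, so $\#B_y=2q-1$ for
almost all $y$. On the other hand, $P'$ vanishes on $\mathbb F_q^\times$ and $P$
permutes this set. So $\#B_y<2q-1$ whenever $y^{q^n}-y\in\mathbb F_q^\times$. This
gives $(q-1)q^n$ exceptional points.

Finally, take the direct sum of $r$ translates of $\cL(g)$ in the variable $y$,
chosen so that their exceptional sets are disjoint. Its breaks on the generic line
are at most $\deg g$, and goodness passes to each summand. So it has the required
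properties.
\end{proof}

\begin{rem}
For any fixed finite set $\Gamma$ of test curves, these examples satisfy
$c_\Gamma(\cE)=O(q)$, uniformly in $r$. So in Theorem \ref{main}(2), neither the
factor $r$ nor the exponent $n+1$ can be lowered by another choice of $\Gamma$ and
$\kappa$.
\end{rem}

\section{Effective generic overconvergence}

In this section, we prove Theorem \ref{main}. The terms of a proper hypercovering
may have larger dimension than $X$, which would spoil the exponent. We use Galois
alterations instead.

We call a functor on overconvergent $F$-isocrystals \emph{elementary} if it is a
composite of functors of three kinds:
\begin{itemize}
\item pull-backs;
\item direct images by finite \'etale morphisms;
\item inverses of pull-backs by finite universal homeomorphisms.
\end{itemize}
The last ones exist by proper descent \cite[7.3]{Sh2}.

\begin{prop}\label{devissage}
Let $Y$ be integral and let $X$ be a $Y$-variety whose generic fibre has dimension
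at most $n$. Then there are a dense open subset $Y^\circ\subseteq Y$ and finitely
many elementary functors $\Phi_\nu$, from $F$-isocrystals on $X$ to those on
$\A^{n_\nu}\times Y^\circ$ with $n_\nu\leq n$, with the following property. If all
the $\Phi_\nu\cE$ are good over an open subset $U\subseteq Y^\circ$, then so is
$\cE$.
\end{prop}

\begin{proof}
We use induction on $n$, starting from the trivial case of an empty generic fibre.
Let $L$ be the perfect closure of $k(Y)$. By de Jong \cite[5.13, 5.15]{dJ}, each
reduced irreducible component $X_a$ of $X_L$ has an alteration $X'_a$ which is
smooth over $L$, with an action of a finite group $G_a$ over $X_a$, such that
$L(X'_a)^{G_a}$ is purely inseparable over $L(X_a)$. The group $G=\prod G_a$ acts on
$\coprod X'_a$, transitively on the geometric fibres over a dense open subset of
$X_L$.

Cover each $X'_a$ by finitely many affine open subsets which are \'etale over an
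affine space. Their nonempty intersections are again of this kind. In characteristic
$p$, an affine scheme which is \'etale over $\A^s_L$ admits a finite \'etale morphism
to $\A^s_L$ \cite[5.2]{Ac}. Choose one for each intersection.

These data are defined over a finite purely inseparable extension of $k(Y)$. So,
after replacing $Y$ by a dense open subset, we obtain the following:
\begin{itemize}
\item a finite universal homeomorphism $Y'\to Y$;
\item data $X'\to X$, $G$, $D$, $D'$ as in Proposition \ref{descent}(2), such that
the generic fibres of $D$ and $D'$ have dimension less than $n$;
\item a finite open covering of $X'$, each of whose nonempty intersections $W$ is
finite \'etale over some $\A^s\times Y'$ with $s\leq n$.
\end{itemize}
For each $W$, pull $\cE$ back to $W$, push it forward to $\A^s\times Y'$, and descend
it to $\A^s\times Y$. By Proposition \ref{descent}(2) and (3), the result has the same
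relative cohomology as $\cE|_W$.

We take these functors, together with those given by induction for $D$ and $D'$. If
they all send $\cE$ to isocrystals which are good over $U$, then $\cE|_{X'}$ is good
over $U$ by Proposition \ref{descent}(1), and so is $\cE$ by Proposition
\ref{descent}(2).
\end{proof}

\begin{lem}\label{test}
Let $\Phi$ be an elementary functor, with all compactifications proper over $k$, and
let $\Gamma'$ be a finite set of test curves on its target variety. Then there are a
constant $\kappa$ and a finite set $\Gamma$ of test curves on its source variety such
that, for all $\cE$,
\[
\rk\Phi\cE\leq\kappa\rk\cE,\qquad c_{\Gamma'}(\Phi\cE)\leq\kappa+c_\Gamma(\cE).
\]
Here $\rk$ denotes the maximum of the rank.
\end{lem}

\begin{proof}
The bound on the rank is clear. For the breaks, it suffices to treat each of the three
kinds of functors. For a pull-back, we compose the test curves with the morphism.

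For a finite universal homeomorphism, we take the normalizations of the reduced
inverse images of the test curves. They are purely inseparable coverings, so the
breaks do not change.

For a finite \'etale morphism, we take the components of the inverse images. The local
monodromy of $\Phi\cE$ is a sum of representations induced from those of $\cE$, from
finitely many fixed open subgroups $J$ of inertia groups $I$. There is a $u_0$,
independent of $\cE$, such that $I^u\subseteq J$ for $u>u_0$. Then
$I^u=J^{\psi(u)}\subseteq J^u$, where $\psi(u)\geq u$ is the Herbrand function. Since
$I^u$ is normal in $I$, it acts trivially on the induced representation for
$u>\max(u_0,c_\Gamma(\cE))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Tubes are insensitive to nilpotents, and replacing $\ol Z$ by the closure of $Z$ does
not change the small strict neighborhoods. So, after removing the intersections of
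the components of $Y$ and treating each component separately, we may assume that
$\ol Y$ is integral, of dimension $m$ say. Take $Y^\circ$ and the $\Phi_\nu$ as in
Proposition \ref{devissage}.

Suppose that $\tau:\ol Y\to\ol Y_0$ is a finite morphism to $\PP^m$ or $\A^m$.
Suppose also that it is \'etale over a dense open subset $U_0\subseteq\A^m$ with
$\tau^{-1}(U_0)\subseteq Y^\circ$. Put
\[
\cE_\nu=(1\times\tau)_*\bigl(\Phi_\nu\cE|_{\A^{n_\nu}\times\tau^{-1}(U_0)}\bigr).
\]
For $U\subseteq U_0$, a triple over $(\tau^{-1}(U),\ol Y)$ is also a triple over
$(U,\ol Y_0)$, and $\Phi_\nu\cE$ is a direct summand of $(1\times\tau)^*\cE_\nu$ over
$\tau^{-1}(U)$. Hence:
\begin{equation}\label{reduce}
\text{if all the $\cE_\nu$ are good over $U$, then $\cE$ is good over $\tau^{-1}(U)$.}
\end{equation}

We prove (1). Goodness is local on $\cZ$, hence on $\ol Y$, and a finite intersection
of dense open sets is dense. So we may assume that $\ol Y$ is affine. Take for $\tau$
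a generically \'etale Noether normalization $\ol Y\to\A^m$, and for $U_0$ a small
principal open set. By (E) and Lemma \ref{compare}, the $\cE_\nu$ are good over a
dense open subset of $U_0$. Then we apply \eqref{reduce}.

As for the Frobenius structure, let $\cE$ be good over $U$, with cohomology isocrystal
$\cF^i$. Since $\sigma$ is an automorphism, the Frobenius pull-back of $\cF^i$ is the
relative cohomology of the base change of $(X,\cE)$ by the Frobenius of $U$. The
relative Frobenius is a finite universal homeomorphism. So Proposition
\ref{descent}(2) and the Frobenius structure of $\cE$ identify this cohomology with
$\cF^i$.

We prove (2). By Kedlaya \cite[Theorem 1]{Ke2}, there is a finite morphism
$\tau:\ol Y\to\PP^m$ which is \'etale over $\A^m$ and sends $\ol Y-Y^\circ$ into the
hyperplane at infinity $H_\infty$. So we can take $U_0=\A^m$. The functors
$\cE\mapsto\cE_\nu$ are elementary, and they depend only on $f$. Apply Lemma
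\ref{test} to each of them and to the generic line of $\A^{n_\nu+m}$. Let $\Gamma$ be
the union of the resulting sets of test curves, and let $\kappa_1$ be the largest of
the resulting constants.

By Theorem \ref{affine}(1), $\cE_\nu$ is good outside a hypersurface $\Delta_\nu$ of
degree at most
\[
m^2\kappa_1r\,(c_\Gamma(\cE)+\kappa_1+3)^{n+1}.
\]
Put $\Delta=\tau^*(H_\infty+\sum_\nu\ol\Delta_\nu)$. By \eqref{reduce}, $\cE$ is good
over $Y-\Delta$, and
\[
\deg\Delta=\Bigl(1+\sum_\nu\deg\Delta_\nu\Bigr)\deg\tau^*H_\infty
\leq\kappa\,r\,(1+c_\Gamma(\cE))^{n+1}
\]
for a constant $\kappa$ which is independent of $\cE$.
\end{proof}

Applying Theorem \ref{main}(1) and noetherian induction, we obtain the
constructibility statement \cite[5.3(2)]{Sh3} on all triples.

\begin{cor}
Let $f$ be as in Theorem \ref{main} and let $\cE$ be an overconvergent $F$-isocrystal
on $(X,\ol X)$. Then there is a finite partition of $Y$ into locally closed
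subvarieties $Y_a$ such that, for all $a$ and $i$, the assignment
$T\mapsto H^i_T(X,\cE)$ is an overconvergent $F$-isocrystal on $(Y_a,\ol Y_a)$. Here
$\ol Y_a$ is the closure of $Y_a$ in $\ol Y$.
\end{cor}

\begin{rem}
Our bound concerns the complement of the open stratum. We do not determine the
optimal degrees of the deeper strata. Also, we use the Frobenius structure, so the
potentially semi-stable isocrystals without one which are allowed in \cite[5.1]{Sh3}
are not treated here.
\end{rem}

\end{document}
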